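\documentclass{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\bar S}
\newcommand{\bA}{\bar A}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathcal E}
\DeclareMathOperator{\inj}{Inj}
\DeclareMathOperator{\dv}{div}

\title{Genus bounds on the small cuspidal eigenvalues of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a finite-area hyperbolic surface of genus $g\ge2$ with $n$ cusps, and let $N(\lambda)$ be the number of its cuspidal eigenvalues in $(0,\lambda]$. Otal and Rosas proved that $N(1/4)\le 2g-3+n$ and conjectured that $N(1/4)\le 2g-3$. We remove the dependence on $n$ below $1/4$ by proving
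\[
N(\lambda)\le \frac{C(g-1)}{1-4\lambda}\qquad\forall\,\lambda<1/4,
\]
with $C$ universal. The order in $g$ is optimal for all $n$ and $\lambda$. We also prove that $N(\lambda)\le (2g-2)/(1-8\lambda)$ for $\lambda<1/8$, and that $N(c/\log 2g)\le 2g-2$. At the endpoint we show that $N(1/4)=O(\log^2 n)$ in each fixed genus, uniformly over moduli space.
\end{abstract}

\section{Introduction}

Let $S$ be a complete, connected, oriented hyperbolic surface of finite area, with genus $g$ and $n\ge1$ cusps. Filling in the cusps gives a compact Riemann surface $\bS$. A \emph{cusp form} is a real $L^2$ eigenfunction of the Laplacian whose mean over every closed horocycle is zero. We list the eigenvalues of the cusp forms, with multiplicity, as $0<\lambda_1\le\lambda_2\le\ldots$, and put $N(\lambda)=\#\{k:\lambda_k\le\lambda\}$. An eigenvalue, or its eigenfunction, is \emph{small} if the eigenvalue is at most $1/4$.

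Otal and Rosas \cite{OR} proved that $S$ has at most $2g-2+n$ small eigenvalues in total, including $0$. They conjectured that the cusps contribute nothing to the cuspidal count, that is,
\begin{equation}\label{eq:conj}
N(1/4)\le 2g-3\qquad (g\ge2).
\end{equation}
For $g\le1$ there are no small cusp forms \cite{Hux,Ota}, so we assume $g\ge2$ throughout. Our main result gives \eqref{eq:conj} up to a constant factor on every interval $(0,1/4-\eps]$.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that every finite-area hyperbolic surface of genus $g\ge2$, with any number of cusps, satisfies
\begin{equation}\label{eq:main}
\sum_k(1-4\lambda_k)_+\le C(g-1)
\qquad\text{and}\qquad
\sum_k(1-8\lambda_k)_+\le 2g-2 .
\end{equation}
In particular, $N(\lambda)\le C(g-1)/(1-4\lambda)$ for all $\lambda<1/4$, and every cuspidal eigenvalue obeys
\[
\lambda_k\ge\frac14\Big(1-\frac{C(g-1)}k\Big)
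\qquad\text{and}\qquad
\lambda_k\ge\frac18\Big(1-\frac{2g-2}k\Big).
\]
\end{theorem}

The second inequality in \eqref{eq:main} says that $\lambda_1+\dots+\lambda_k\ge(k-2g+2)/8$. The conjecture would give $(k-2g+3)/4$ here. Near the bottom of the spectrum we come much closer to the conjectured count.

\begin{theorem}\label{thm:bottom}
There is a universal constant $c>0$ such that
\[
N(\lambda)\le(2g-2)\big(1+e^{-c/\lambda}\big)\qquad\forall\,\lambda\in(0,c].
\]
In particular, at most $2g-2$ cuspidal eigenvalues lie in $(0,c/\log 2g]$.
\end{theorem}

Finally we count all the small cusp forms, including those with eigenvalue exactly $1/4$. Let $V=2\pi(2g-2+n)$ be the area of $S$. Let $m(S)$ be the number of non-trivial unoriented free homotopy classes in $\bS$ that contain a simple closed geodesic of $S$ of length at most $1/V$. These geodesics are disjoint, so $m(S)\le3g-3$.

\begin{theorem}\label{thm:endpoint}
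There is a universal constant $C$ such that
\[
N(1/4)\le C\,16^{m(S)}\,g\log^2(g+n).
\]
\end{theorem}

In fixed genus this replaces the linear dependence on $n$ in \cite{OR} by $\log^2n$, for every hyperbolic metric. If the systole exceeds $1/V$, the bound is $Cg\log^2(g+n)$. This case includes all torsion-free subgroups of finite index in the modular group.

Section \ref{sec:sharp} shows that the order $g$ and the threshold $1/4$ in Theorem \ref{thm:main} are optimal. It also shows that the coefficient $2$ of $g$ in \eqref{eq:main} and in Theorem \ref{thm:bottom} cannot be lowered. We do not prove \eqref{eq:conj} itself, and our bound at the endpoint still depends on $n$.

\begin{remark*}
A constant is universal if it depends on nothing at all. We write $X\lesssim Y$ when $X\le CY$ for a universal $C$, and $X\asymp Y$ when this holds in both directions.
\end{remark*}

\subsection{Related work}

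A closed surface has at most $2g-3$ non-zero small eigenvalues \cite{OR}. Gross, Lachman and Nachmias \cite{GLN} gave a sharp lower bound for the $k$-th of them in terms of $k$, $g$ and the injectivity radius. Their paper is our starting point: we ask for lower bounds in terms of $k$ and $g$ in the presence of cusps, where the number of small eigenvalues in question is itself unknown. Like them, we use a conformal change of metric and estimate the spectral kernel on the diagonal.

Huxley \cite{Hux} and Otal \cite{Ota} ruled out small cusp forms in genus $0$ and $1$. Otal also proved that a \emph{single} small cuspidal eigenvalue has multiplicity at most $2g-3$. Mondal \cite{Mon} obtained bounds of the conjectured type in certain regions near the boundary of moduli space. The Otal--Rosas bound has been extended to general metrics \cite{BMM} and to pseudo-Laplacians \cite{BMP}; the latter paper also reviews the status of \eqref{eq:conj}. We know of no earlier bound on $N(\lambda)$, for any fixed $\lambda>0$, that holds for all surfaces of a given genus $g\geq 2$ and is independent of $n$.

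Cuspidality is essential. Hide and Thomas \cite{HT} showed that when $g\lesssim n$, \emph{every} surface has $\gtrsim n$ small eigenvalues. By Theorem \ref{thm:endpoint}, in fixed genus all but $O(\log^2n)$ of them are non-cuspidal.

\subsection{Comparison with the closed surface}

The nodal domains of a small cusp form are incompressible in $\bS$. This is the observation behind \cite{Ota}. It applies to a linear combination of cusp forms only when they share an eigenvalue, and this is what prevents the topological method of \cite{OR} from proving \eqref{eq:conj}.

Our approach is to convert the observation into quadratic inequalities for one cusp form at a time, and then to sum them over an orthonormal family. Let $dA$ and $d\bA$ be the area forms of the hyperbolic metrics of $S$ and $\bS$. By the Schwarz lemma, $d\bA\le dA$. Our basic geometric result says that a cusp form with eigenvalue below $1/4$ keeps a definite share of its mass when the cusps are filled in, however many there are.

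\begin{theorem}\label{thm:mass}
If $f$ is a cusp form with eigenvalue $\lambda\le1/4$, then
\[
\int f^2\,d\bA\ge(1-4\lambda)\int f^2\,dA .
\]
\end{theorem}

The proof uses the IMS localization formula (see \cite{Sim}). Summing such inequalities by means of Bessel's inequality is in the spirit of Li and Yau \cite{LY}.

\subsection*{Organization}

Section \ref{sec:prelim} collects facts on nodal domains and thin parts. Section \ref{sec:local} contains the proof of Theorem \ref{thm:mass} and a variant of it. Theorems \ref{thm:main}, \ref{thm:bottom} and \ref{thm:endpoint} are proved in Sections \ref{sec:main}, \ref{sec:bottom} and \ref{sec:endpoint}, and the examples are in Section \ref{sec:sharp}.

\section{Geometric preliminaries}\label{sec:prelim}

Norms, gradients and injectivity radii refer to the metric of $S$ unless stated otherwise. Write
\[
\E(v)=\int|\nabla v|^2\,dA,\qquad Q(v)=\E(v)-\frac14\int v^2\,dA .
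\]
The measure $|\nabla v|^2dA$ is conformally invariant, so $\E$ is also the Dirichlet energy of $\bS$.

A cusp form is real analytic and decays rapidly in the cusps, together with its derivatives. Extended by zero at the punctures, it is continuous on $\bS$ and belongs to $H^1(\bS)$. We also use the mean value property: for an eigenfunction on $\HH$ with eigenvalue $\lambda\in[0,1/4]$, the average over a ball of radius $r\le1$ equals the value at the center times a factor $\mu(\lambda,r)\asymp1$.

\subsection{Nodal domains}

Call a proper open subset of a complete oriented hyperbolic surface \emph{elementary} if the fundamental group of each of its components has cyclic (possibly trivial) image in that of the surface. The next lemma is standard.

\begin{lemma}\label{lem:elem}
Let $U$ be elementary.
\begin{enumerate}
\item[(1)] The area of a relatively compact domain in $U$ is at most its perimeter.
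\item[(2)] Let $v\in H^1$ be locally Lipschitz, vanish off $U$ and tend to $0$ at infinity. Then $Q(v)\ge0$, with equality only if $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each component of $U$ lifts isometrically to $\HH$ or to a cyclic quotient of $\HH$. These surfaces carry a vector field $X$ with $|X|\le1$ and $\dv X=1$. Indeed, take $-y\partial_y$ on $\HH$ or on a parabolic quotient, and $\tanh r\,\partial_r$ on a hyperbolic quotient, where $r$ is the signed distance to the closed geodesic. The divergence theorem gives (1).

For (2) we may assume $v\ge0$. Integrating by parts for $(v-\eps)_+$ and letting $\eps\to0$ gives $Q(v)\ge\int_U|\nabla v+vX/2|^2dA$. If $Q(v)=0$, then $|\nabla v|\le v/2$ almost everywhere. Since $v$ vanishes somewhere, it then vanishes identically.
\end{proof}

For a cusp form $f$ let $U_f=\{x\in S:f(x)\ne0\}$. The components of $U_f$ are the nodal domains. The following lemma is essentially due to Otal \cite{Ota}; we include a proof.

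\begin{lemma}\label{lem:nodal}
Let $f$ be a small cusp form.
\begin{enumerate}
\item[(1)] No nodal domain of $f$ is elementary in $S$.
\item[(2)] If a Jordan curve in $U_f$ bounds a disc $D\subset\bS$, then $D\subset U_f$.
\item[(3)] For each nodal domain $\Omega$, the map $\pi_1(\Omega)\to\pi_1(\bS)$ is injective. Consequently, if $U\subset\bS$ is an open disc or annulus, then $U\cap U_f$ is elementary in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a nodal domain $\Omega$ we have $Q(f1_\Omega)=(\lambda-\frac14)\int_\Omega f^2dA\le0$, so (1) follows from Lemma \ref{lem:elem}.

For (2), suppose first that some such disc contains a puncture. Among those that do, choose $D$ with the fewest punctures, and say $f>0$ on $\partial D$. Since $f$ has mean zero on horocycles, $D$ contains a negative nodal domain $\Omega$. By minimality, every Jordan curve in $\Omega$ encloses either none or all of the punctures of $D$. A compact connected subsurface of $\Omega$ is therefore a disc with holes, at most one of which contains punctures. Filling the other holes gives a disc or an annulus in $S$. The image of $\pi_1(\Omega)$ in the free group $\pi_1(S)$ is thus locally cyclic, hence cyclic, contradicting (1).

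So any disc $D$ as in (2) lies in $S$. If $f>0$ on $\partial D$, then $f\ge0$ in $D$ by (1), and $f>0$ in $D$ by the strong minimum principle.

For (3), exhaust $\Omega$ by compact connected subsurfaces. Add to each of them the discs in $\bS$ bounded by its null-homotopic boundary curves. By (2) the result still lies in $\Omega$. It is either a disc or a subsurface with essential boundary, so its fundamental group injects into $\pi_1(\bS)$. For the last assertion, the fundamental group of a component of $U\cap\Omega$ has cyclic image in $\pi_1(\bS)$, hence in $\pi_1(\Omega)$, hence in $\pi_1(S)$.
\end{proof}

\subsection{Tubes}

A \emph{tube} is a cusp region bounded by a horocycle of length $2$, or a collar bounded by two equidistant curves of length $2$ around a simple closed geodesic of length $\ell\le1/2$. By the collar lemma \cite[Chapter 4]{Bus}, the tubes are embedded and have disjoint interiors, and $\inj\gtrsim1$ outside them. At most $3g-3+n$ of them are collars.

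A collar has conformal coordinates $(t,\theta)\in[0,L]\times\mathbb R/2\pi\mathbb Z$ with $L\asymp1/\ell$. For a cusp we take $t\ge0$ and $L=\infty$. Put $d=\min(t,L-t)$. Then
\[
dA=\rho^2\,dt\,d\theta,\qquad \rho\le1/\pi,\qquad \inj\asymp\rho\asymp\frac1{1+d},
\]
and $\rho$ is a function of $d$. The curves $\{t=\text{const}\}$ are the \emph{circles} of the tube.

A tube of $S$ is \emph{trivial} if its circles are null-homotopic in $\bS$, and \emph{essential} otherwise. Cusps are trivial. A circle of a trivial tube bounds a disc containing a puncture. Hence, by Lemma \ref{lem:nodal}(2),
\begin{equation}\label{eq:vanish}
\text{a small cusp form has a zero on every circle of every trivial tube.}
\end{equation}

For a small cusp form $f$ and a tube $T$, let $z_T(f)$ be the function of $t$ obtained by averaging $f$ over the circles. Put $e_T(f)=\int_{T\cap\{1/2\le d\le1\}}|\nabla f|^2dA$. Caccioppoli's inequality gives
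\begin{equation}\label{eq:cacc}
e_T(f)\lesssim\int_{T\cap\{d\le2\}}f^2\,dA .
\end{equation}

\begin{lemma}\label{lem:decay}
Let $f$ be a small cusp form. On each circle of $T$ with $d\ge1$ we have $(f-z_T(f))^2\lesssim e^{-d}e_T(f)$. If $f$ has a zero on that circle, then also $f^2\lesssim e^{-d}e_T(f)$ there.
\end{lemma}

\begin{proof}
We have $f_{tt}+f_{\theta\theta}+\lambda\rho^2f=0$. Let $q(t)=\int f_\theta^2\,d\theta$. By Wirtinger's inequality,
\[
q''\ge2\int f_{\theta\theta}^2\,d\theta-2\lambda\rho^2q\ge q .
\]
For $a\in[1/2,1]$ the maximum principle gives $q(t)\le q(a)e^{a-t}+q(L-a)e^{a-(L-t)}$ on $[a,L-a]$. In a cusp $q\to0$ and the second term is absent. Averaging over $a$ gives $q\lesssim e^{-d}e_T(f)$. Finally, the squared oscillation of $f$ on a circle is at most $2\pi q$.
\end{proof}

\section{Localization on the closed surface}\label{sec:local}

\subsection{Proof of Theorem \ref{thm:mass}}

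Let $\pi:\HH\to\bS$ be the universal covering. Give $\hat S=\pi^{-1}(S)$ the complete hyperbolic metric lifted from $S$, and let $\hat f=f\circ\pi$. By Lemma \ref{lem:nodal}(3), the nodal domains of $\hat f$ are simply connected. Hence Lemma \ref{lem:elem} gives
\begin{equation}\label{eq:cover}
Q_{\hat S}(\psi\hat f)\ge0\qquad\forall\,\psi\in C_c^\infty(\HH).
\end{equation}

The bottom of the spectrum of $\HH$ is $1/4$, and it is approached by compactly supported radial functions. So for any $\eps>0$ there is a smooth kernel $\psi_y(x)$, a compactly supported function of the distance between $x$ and $y$ in $\HH$, such that for every $x$
\[
\int_\HH\psi_y(x)^2\,dy=1,\qquad \int_\HH|\nabla\psi_y(x)|_\HH^2\,dy\le\frac14+\eps .
\]
Differentiating the first identity gives $\int\psi_y\nabla\psi_y\,dy=0$.

Take $\psi=\psi_y$ in \eqref{eq:cover} and integrate over $y$ in a fundamental domain for $\bS$. The integrand is invariant under the diagonal action of the deck group on $(x,y)$. We may therefore let $x$ range over the fundamental domain and $y$ over all of $\HH$. The cross term vanishes, and conformal invariance of $|\nabla\psi_y|^2dA$ leaves
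\[
0\le Q(f)+\Big(\frac14+\eps\Big)\int f^2\,d\bA .
\]
Since $Q(f)=(\lambda-\frac14)\int f^2dA$, letting $\eps\to0$ finishes the proof. \qed

\subsection{Localization in the thick part}

Cusp forms can be large in the thin part of $\bS$, so we also need a version of Theorem \ref{thm:mass} in which the measure avoids that part.

On each tube of $\bS$ take a smooth function of $d$ that equals $0$ for $d\le1/2$ and $1$ for $d\ge1$. Cover the region where none of these functions equals $1$ by balls of a small fixed radius with bounded overlap, and take bump functions on the doubled balls. Divide all these functions by the square root of the sum of their squares. We obtain smooth functions $\chi_j\geq 0$ on $\bS$ with $\sum\chi_j^2=1$, supported in open discs and annuli $U_j$ with bounded overlap. The measure
\[
dW=\sum_j|\nabla\chi_j|^2\,dA
\]
satisfies $dW\lesssim d\bA$, so its total mass is $\lesssim g$. It vanishes wherever the injectivity radius of $\bS$ is below some universal $\eps_0>0$.

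Write $W(f)=\int f^2dW$. For a small cusp form $f$, each $Q(\chi_jf)$ is non-negative by Lemmas \ref{lem:elem} and \ref{lem:nodal}(3). Expanding the sum gives
\begin{equation}\label{eq:ims}
0\le\sum_jQ(\chi_jf)=W(f)-\Big(\frac14-\lambda\Big)\int f^2\,dA .
\end{equation}

A circle of an essential tube of $S$ is a non-contractible loop of length at most $2\pi\rho$ in $\bS$. We can therefore fix a universal $d_0\ge3$ such that $W$ vanishes on the part $\{d\ge d_0-1\}$ of every essential tube of $S$. For each tube $T$ of $S$ put $T'=T\cap\{d>d_0\}$, and let $S_1=S\setminus\bigcup_TT'$.

\begin{lemma}\label{lem:trace}
Let $f_1,\dots,f_k$ be small cusp forms such that $\int_{S_1}(\sum c_if_i)^2dA\le4|c|^2$ for all $c\in\mathbb R^k$. Then $\sum_iW(f_i)\lesssim g$.
\end{lemma}

\begin{proof}
It suffices to show that $K(x)=\sum f_i(x)^2$ is bounded by a universal constant $W$-almost everywhere.

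Suppose first that $x$ lies outside all tubes, or has $d\le d_0-1$. Then $S_1$ contains an embedded ball $B$ of fixed radius around $x$. The hypothesis with $c_i=\int_Bf_i\,dA$ and the Cauchy--Schwarz inequality give $|c|^2\le4\,\mathrm{Area}(B)$. By the mean value property, $K(x)\lesssim1$.

If $x$ lies in a trivial tube $T$ and $d>d_0-1$, then \eqref{eq:vanish}, Lemma \ref{lem:decay} and \eqref{eq:cacc} give $K(x)\lesssim\int_{T\cap\{d\le2\}}K\,dA\lesssim1$. On the remaining points $W$ vanishes.
\end{proof}

\section{Proof of the genus bound}\label{sec:main}

We prove Theorem \ref{thm:main}. Let $f_1,\dots,f_k$ be orthonormal small cusp forms with eigenvalues $\lambda_1,\dots,\lambda_k$. By \eqref{eq:ims} and Lemma \ref{lem:trace},
\[
\sum_{i=1}^k\Big(\frac14-\lambda_i\Big)\le\sum_{i=1}^kW(f_i)\lesssim g .
\]
This is the first inequality in \eqref{eq:main}.

For the second, let $\phi_0,\dots,\phi_{2g-3}$ be the first $2g-2$ eigenfunctions of $\bS$, orthonormal in $L^2(d\bA)$. The next eigenvalue of $\bS$ exceeds $1/4$ by \cite{OR}, so
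\begin{equation}\label{eq:closed}
\int v^2\,d\bA\le4\E(v)+\sum_{j=0}^{2g-3}\Big(\int v\phi_j\,d\bA\Big)^2\qquad\forall\,v\in H^1(\bS).
\end{equation}
Together with Theorem \ref{thm:mass} this gives $1-8\lambda_i\le\sum_j(\int f_i\phi_j\,d\bA)^2$. For each $j$, Bessel's inequality in $L^2(dA)$ gives
\[
\sum_{i=1}^k\Big(\int f_i\phi_j\,d\bA\Big)^2\le\int\phi_j^2\Big(\frac{d\bA}{dA}\Big)^2dA\le\int\phi_j^2\,d\bA=1 .
\]
Hence $\sum_{i\le k}(1-8\lambda_i)\le2g-2$, and we take $k=N(1/8)$. \qed

\section{The bottom of the spectrum}\label{sec:bottom}

For Theorem \ref{thm:bottom} we compare $dA$ with $d\bA$ for all linear combinations of cusp forms at once. The error in this comparison comes only from deep inside the trivial tubes, where each individual cusp form is exponentially small.

Write $d\bA=e^{-2u}dA$ and $w=1-e^{-2u}$. Both metrics have curvature $-1$, so $\dv\nabla u=w$.

\begin{lemma}\label{lem:grad}
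Outside the trivial tubes, $|\nabla u|^2\lesssim w$. On a trivial tube, $|\nabla u|\lesssim1/\rho$ and $w\gtrsim1$.
\end{lemma}

\begin{proof}
Fix $x\in S$ and uniformize $S$ and $\bS$ by the unit disc, with $0$ lying over $x$. The inclusion $S\subset\bS$ lifts to a holomorphic self-map $\Phi(\zeta)=a_1\zeta+a_2\zeta^2+\ldots$ of the disc, and
\[
e^{-u}=\frac{|\Phi'|(1-|\zeta|^2)}{1-|\Phi|^2}.
\]
So at $x$ we have $w=1-|a_1|^2$ and $|\nabla u|=|a_2/a_1|$. The Schwarz--Pick lemma for $\Phi(\zeta)/\zeta$ gives $|a_2|\le w$. If $\Phi$ is injective on $\{|\zeta|<r\}$, Bieberbach's inequality gives $|a_2/a_1|\le2/r$. Note that $\Phi$ identifies two points exactly when they differ by an element of the kernel of $\pi_1(S)\to\pi_1(\bS)$.

Outside the trivial tubes, every sufficiently short non-contractible loop at $x$ is homotopic to a power of a circle of an essential tube, and so is not in this kernel. Thus $r\gtrsim1$ and $|\nabla u|\lesssim1$, which suffices if $w\ge3/4$. Otherwise $|a_1|\ge1/2$, and $|\nabla u|^2\le4w^2\le4w$.

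In a trivial tube we can take $r\asymp\inj(x)\asymp\rho$. The circle through $x$ has length at most $2$ and is in the kernel. So $\Phi$ has a zero $\zeta_1$ with $0<|\zeta_1|\le\tanh1$, and the Schwarz lemma gives $|a_1|\le|\zeta_1|$. Hence $w\gtrsim1$.
\end{proof}

\begin{lemma}\label{lem:hardy}
Let $M\ge2$, let $f$ be a finite linear combination of cusp forms, and put
\[
D(f)=\sum_{T\ \mathrm{trivial}}\ \int_{T\cap\{d\ge M-1\}}f^2\,dt\,d\theta .
\]
Then $\int f^2w\,dA\le C_0M\,(\E(f)+D(f))$, with $C_0$ universal.
\end{lemma}

\begin{proof}
Let $v=\min(1,(M-d)_+)f$ on the trivial tubes and $v=f$ elsewhere. Then $v$ has compact support and $\E(v)\le2\E(f)+2D(f)$. With $X=\int v^2w\,dA$ we also have $\int f^2w\,dA\le X+D(f)$. It remains to show that $X\lesssim M\E(v)$.

On a trivial tube, $v$ is supported in $\{d\le M\}$. Integrating along the lines $\{\theta=\text{const}\}$ gives
\[
\int_Tv^2\,dt\,d\theta\lesssim M\int_{T\cap\{d\le1\}}v^2\,dA+M^2\int_T|\nabla v|^2\,dA .
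\]
By Lemma \ref{lem:grad}, it follows that $\int v^2|\nabla u|^2dA\lesssim MX+M^2\E(v)$. Since $X=-2\int v\,\nabla v\cdot\nabla u\,dA$, the Cauchy--Schwarz inequality gives $X^2\lesssim\E(v)\,(MX+M^2\E(v))$. Hence $X\lesssim M\E(v)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bottom}}

Let $k=N(\lambda)$, and let $f_1,\dots,f_k$ be the corresponding orthonormal cusp forms, with span $E$. Put $M=1/(4C_0\lambda)$. We may assume that $\lambda\le1/16$ and $M\ge2$. By \eqref{eq:vanish} and Lemma \ref{lem:decay},
\begin{equation}\label{eq:D}
D(f_i)\lesssim e^{-M}\sum_Te_T(f_i)\le e^{-M}\lambda .
\end{equation}
Let $E'\subset E$ be the subspace orthogonal to $\phi_0,\dots,\phi_{2g-3}$ in $L^2(d\bA)$. For a unit vector $f\in E'$ we have $\E(f)\le\lambda$, so \eqref{eq:closed} and Lemma \ref{lem:hardy} give
\[
1=\int f^2\,d\bA+\int f^2w\,dA\le4\lambda+C_0M\lambda+C_0MD(f)\le\frac12+\frac{D(f)}{4\lambda}.
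\]
Thus $D(f)\ge2\lambda$. The trace of the non-negative form $D$ on $E'$ is at most its trace on $E$. By \eqref{eq:D},
\[
k-(2g-2)\le\dim E'\lesssim e^{-M}k .
\]
For $\lambda$ below a universal constant this yields $k\le(2g-2)(1+e^{-M/2})$, which is the first claim. If $\lambda\le c/\log2g$, then $(2g-2)e^{-c/\lambda}<1$, and the second claim follows. \qed

\section{The endpoint}\label{sec:endpoint}

At $\lambda=1/4$ the inequality \eqref{eq:ims} gives no lower bound on $W(f)$. We first recover one from the finiteness of the area.

\begin{lemma}\label{lem:log}
For every small cusp form $f$ and every $\delta\in(0,1]$,
\[
\int_{\{\inj\ge\delta\}}f^2\,dA\lesssim\log^2(V/\delta)\,W(f).
\]
\end{lemma}

\begin{proof}
Regard the functions $\chi_j|f|$ as a single bounded function $v$ on the disjoint union of the elementary sets $U_j\cap U_f$. This union has area at most $A$ for some $A\asymp V$ with $A\ge V$. By \eqref{eq:ims}, $Q(v)\le W(f)$.

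Let $v^*:(0,A]\to[0,\infty)$ be the decreasing rearrangement of $v$, so that $v^*(A)=0$. By Lemma \ref{lem:elem}(1), a superlevel set of area $a$ has perimeter at least $a$. The coarea formula and the Cauchy--Schwarz inequality therefore give the P\'olya--Szeg\H o inequality
\[
\E(v)\ge\int_0^Aa^2\,(v^*)'(a)^2\,da .
\]
In terms of $h(\tau)=e^{\tau/2}v^*(e^\tau)$, which vanishes at $-\infty$ and at $\log A$, this reads $\int h'^2d\tau\le Q(v)$. Hence
\[
v^*(a)^2\le W(f)\,\frac{\log(A/a)}a .
\]
Split $v$ into $\min(v,v^*(\delta^2))$ and the remainder, and sum each part over $j$. Since $|f|\le\sum\chi_j|f|$ and the overlap is bounded, we obtain $|f|\le p+q$ on $S$, with $p,q\geq 0$ and
\[
\|p\|_2^2\lesssim\log^2(V/\delta)\,W(f),\qquad
\|q\|_1^2\le\Big(\int_0^{\delta^2}v^*\,da\Big)^2\lesssim\delta^2\log(V/\delta)\,W(f).
\]

Let $\mathcal M$ be the operator that averages over unit balls in the universal cover of $S$. It is a contraction on $L^1(S)$ and on $L^2(S)$, and $|f|\lesssim\mathcal Mp+\mathcal Mq$ by the mean value property. If $\inj(x)\ge\delta$, a packing argument shows that the unit ball around a lift of $x$ covers each point of $S$ at most $O(\delta^{-2})$ times. So $\mathcal Mq(x)\lesssim\delta^{-2}\|q\|_1$, and
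\[
\int_{\{\inj\ge\delta\}}f^2\,dA\lesssim\|p\|_2^2+\delta^{-2}\|q\|_1^2 . \qedhere
\]
\end{proof}

This lemma does not control the mass in very long essential tubes. To handle them we will select cusp forms whose inner products over these tubes are almost non-negative. Call a tube \emph{signed} for $f$ if one of its circles lies in $U_f$. By \eqref{eq:vanish}, signed tubes are essential.

\begin{lemma}\label{lem:two}
A small cusp form has at most two signed tubes in each free homotopy class of $\bS$.
\end{lemma}

\begin{proof}
Otherwise $U_f$ contains circles from three distinct tubes that are homotopic in $\bS$. Two of them bound an annulus in $\bS$ containing the third, $\sigma$. By Lemma \ref{lem:nodal}(1) and (3), the nodal domain $\Omega\supset\sigma$ is not contained in the interior of this annulus. So $\Omega$ contains one of its boundary circles $\sigma'$, and an arc joining $\sigma$ to $\sigma'$ in the annulus between them. That annulus contains a puncture, because $\sigma$ and $\sigma'$ are not homotopic in $S$. A Jordan curve in it that runs close to $\sigma$, the arc and $\sigma'$ lies in $\Omega$ and bounds a disc containing the puncture. This contradicts Lemma \ref{lem:nodal}(2).
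\end{proof}

\subsection{Proof of Theorem \ref{thm:endpoint}}

Since $N(1/4)\le V$ by \cite{OR}, we may assume that $V$ exceeds any given universal constant. Let $\mathcal C$ be the set of collars with $\ell\le1/V$. There are at most $V$ of them, and each has $L\gtrsim V$. Define
\[
\langle f,h\rangle_0=\int_Sfh\,dA-\sum_{T\in\mathcal C}\int_{T'}z_T(f)\,z_T(h)\,dA .
\]
This is the $L^2$ inner product after the circle averages have been subtracted on each $T'$ with $T\in\mathcal C$. In particular $\|f\|_0^2\ge\int_{S_1}f^2dA$.

Let $f$ be a small cusp form. If $T\in\mathcal C$, or if $T$ is a cusp (where $z_T(f)=0$), Lemma \ref{lem:decay} and \eqref{eq:cacc} give
\[
\int_{T'}(f-z_T(f))^2dA\lesssim\int_{T\cap\{d\le2\}}f^2dA .
\]
Outside these sets $T'$ we have $\inj\gtrsim1/V$. So Lemma \ref{lem:log} yields
\begin{equation}\label{eq:light}
\|f\|_0^2\lesssim\log^2V\cdot W(f).
\end{equation}
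Take $N(1/4)$ small cusp forms $f_i$ that are orthogonal in $L^2(dA)$, scaled so that $\|f_i\|_0=1$.

\medskip\noindent\emph{Step 1: choosing signs.}
On $T\in\mathcal C$ the function $z=z_T(f_i)$ solves $z''+\lambda_i\rho^2z=0$. So do its even and odd parts with respect to $t=L/2$. By Lemma \ref{lem:elem}(2), a non-zero solution has at most one zero. Hence the even part has the sign of $z(L/2)$ everywhere, and the odd part has the sign of $(t-L/2)z'(L/2)$. Even and odd functions are orthogonal on $T'$. Therefore
\begin{equation}\label{eq:sign}
\int_{T'}z_T(f_i)\,z_T(f_j)\,dA\ge0
\end{equation}
whenever the vectors $(z(L/2),z'(L/2))$ of $f_i$ and $f_j$ lie in a common closed quadrant.

Assign a uniformly random closed quadrant to each $T\in\mathcal C$, independently. Keep $f_i$ if, on each of its signed tubes in $\mathcal C$, its vector lies in the assigned quadrant. By Lemma \ref{lem:two}, this happens with probability at least $4^{-2m(S)}$. So for some assignment we keep $k\ge16^{-m(S)}N(1/4)$ forms, say $f_1,\dots,f_k$. For these, \eqref{eq:sign} holds whenever $T$ is signed for both $f_i$ and $f_j$.

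\medskip\noindent\emph{Step 2: unsigned tubes are negligible.}
Suppose that $T\in\mathcal C$ is not signed for $f_i$, and let $z=z_T(f_i)$. By \eqref{eq:cacc}, $e_T(f_i)\lesssim1$. Lemma \ref{lem:decay} gives $|z|\lesssim e^{-L/4}$ for $|t-L/2|\le1$, and the equation for $z$ then gives the same bound on $|z'|$ there. Since $|z''|\le|z|/(2\pi)^2$, Gr\"onwall's inequality shows that on all of $T$
\[
|z|\lesssim e^{-L/4+L/(4\pi)}\le e^{-L/10}.
\]
For any $j$, Lemma \ref{lem:trace} applied to the single function $f_j$ gives $W(f_j)\lesssim g$. Lemma \ref{lem:log} with $\delta\asymp1/L$ then gives $\int_Tf_j^2dA\lesssim g\log^2(VL)\lesssim L^2$. Tubes have bounded area, so
\[
\Big|\int_{T'}z_T(f_i)\,z_T(f_j)\,dA\Big|\lesssim Le^{-L/10}.
\]
As $L\gtrsim V$ and $V$ is large, the left side is at most $V^{-2}$.

\medskip\noindent\emph{Step 3: counting.}
The $f_i$ are orthogonal in $L^2(dA)$, so Steps 1 and 2 give $\langle f_i,f_j\rangle_0\le1/V\le1/k$ for distinct $i,j\le k$. Thus $\|\sum c_if_i\|_0^2\le2|c|^2$ when all $c_i\ge0$. Splitting a general $c$ into its positive and negative parts gives $\|\sum c_if_i\|_0^2\le4|c|^2$. So Lemma \ref{lem:trace} applies to $f_1,\dots,f_k$. With \eqref{eq:light} we conclude that
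\[
k\lesssim\log^2V\sum_{i=1}^kW(f_i)\lesssim g\log^2V .
\]
Since $N(1/4)\le16^{m(S)}k$, this proves the theorem. \qed

\section{Sharpness}\label{sec:sharp}

The examples combine symmetry with Buser's classical test functions \cite[Chapter 8]{Bus}. A pair of pants whose three boundary geodesics have length $\eps$ supports a function with Rayleigh quotient $\lesssim\eps$. It equals $1$ off the half-collars and decreases linearly in $t$ to $0$ at the boundary.

\medskip\noindent\emph{The order $g$.}
Fix $g\ge2$ and $n\ge1$. Let $Y$ be a sphere with $g+1$ holes, built from $g-1$ such pairs of pants. Take a hyperbolic annulus bounded on one side by a closed geodesic of length $\eps$, and on the other by a cycle of $n$ complete geodesics meeting at $n$ ideal vertices. Its double $Z$ along these $n$ geodesics has $n$ cusps and two boundary geodesics.

Glue $Y$ to its mirror image along $g$ boundary curves, and insert $Z$ at the last one. The resulting surface has genus $g$ and $n$ cusps, and it has a reflection that fixes every cusp. Odd functions have mean zero on closed horocycles, so the odd spectrum is discrete and cuspidal. The pants of $Y$ provide $g-1$ odd test functions with disjoint supports. By the minimax principle, $N(C\eps)\ge g-1$. Hence the order $g$ in Theorem \ref{thm:main} is attained for every $n$ and every $\lambda\in(0,1/4)$.

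\medskip\noindent\emph{The threshold $1/4$.}
In the same example, the reflection exchanges the two collars around $\partial Z$. Fix $\lambda>1/4$. As $\eps\to0$, each collar supports arbitrarily many disjointly supported functions with Rayleigh quotient below $\lambda$: multiply $(\cosh r)^{-1/2}$ by long cutoffs in the distance $r$ to the core. Extending them oddly shows that $N(\lambda)\to\infty$. So above $1/4$ there is no bound in terms of the topology.

\medskip\noindent\emph{The coefficient $2$.}
Let $g=s^2$. Take a pair of pants with two cusps and a boundary geodesic of length $\eps$. Form its cyclic cover of degree $s$ with monodromies $1$ and $-1$ at the cusps. This is a sphere with two cusps and $s$ holes. To the holes attach, equivariantly, $s$ copies of a one-holed surface of genus $s$ built from $2s-1$ pairs of pants as above.

The resulting surface has genus $g$ and a symmetry of order $s$ that fixes both cusps. Functions whose average over this cyclic group vanishes have mean zero on closed horocycles. The minimax principle gives
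\[
N(C\eps)\ge(s-1)(2s-1)=2g-3\sqrt g+1 .
\]
Thus $2g-2$ cannot be replaced by $(2-\eta)g$, for any fixed $\eta>0$, in \eqref{eq:main} or in Theorem \ref{thm:bottom}.

\end{document}
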